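\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\Kb}{\bar K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\be}{\mathbf{e}}

\numberwithin{equation}{section}

\title{On closed geodesic circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle \vspace{-1.5cm}
\begin{abstract}\footnotesize
We consider curves of constant geodesic curvature $\ka$ (geodesic
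circles) on a closed oriented Riemannian surface. The number $\ka$ is
a ``Zoll value'' if these curves are all closed and fibre the unit
tangent bundle. We prove that if, for one Zoll value, all the circles
enclose the same area, then the Gaussian curvature is constant. In
particular, a Zoll sphere whose geodesics all bisect the area is
round. We deduce that a surface of non-constant curvature has only
finitely many Zoll values. This extends the theorem of Darboux and
Baule, which concerns arbitrarily small circles, to an arbitrary
infinite set of curvatures. The metric is only assumed smooth and need
not be close to one of constant curvature. We compare these results
with what happens for Zoll metrics and for general magnetic flows.
\end{abstract}

\tableofcontents

\section*{Introduction}

This paper is about the extent to which a surface is determined by the
fact that its curves of constant geodesic curvature close up. On a
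surface of constant Gaussian curvature $K$, the curves of geodesic
curvature $\ka$ are closed whenever $K+\ka^2>0$. On the other hand,
Zoll's surfaces show that closedness for the single value $\ka=0$ does
not force $K$ to be constant. The main result is that infinitely many
values of $\ka$ always do, wherever these values lie
(Theorem~\ref{thmfinite}).

Earlier this was established by Baule~\cite{baule} for values tending
to infinity, that is, for small circles. His proof is local. A circle
of moderate size, and still more a closed geodesic, is a global
object, and no expansion near a point is available for it.

We proceed as follows. When Zoll values accumulate, the limiting
circles acquire an extra property: they are critical points of the
enclosed area. The Jacobi fields along a closed circle draw a closed
plane curve, and the extra property says that the region bounded by
this curve has its centroid at the origin. The Blaschke--Santal\'o
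inequality then bounds the integral of $K$ along the circle. For
topological reasons the bound is attained on average, so it is
attained on every circle. This gives a rigidity theorem for a single
value of $\ka$ (Theorem~\ref{thmarea}). For $\ka=0$ it states that
\textit{a Zoll sphere whose geodesics all divide the area in half is
round}, which contains Green's theorem~\cite{green} on the projective
plane. We know of no earlier proof of either of the two theorems.

We do not decide whether one non-zero Zoll value, with no condition on
the areas, already forces constant curvature.

\textit{Remark.} The assertion that a surface with closed geodesic
circles has constant curvature goes back to Darboux; see~\cite{baule}.
Geodesic circles are the trajectories of a charge in a constant
magnetic field, and the recent work on the subject is written in this
language. Asselle and Lange~\cite{al} characterized the constant
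systems on surfaces of positive genus as those that are Zoll at every
energy. They also studied weak fields through the persistence of
closed geodesics. Asselle and Benedetti~\cite{ab} proved rigidity for
arbitrarily strong fields, not necessarily constant. For the
construction of Zoll magnetic systems see~\cite{ab,abb,bp}, and for
Zoll metrics see~\cite{besse,guillemin}. Averaging a sharp inequality
over all geodesics is the method of Hopf~\cite{hopf} and
Green~\cite{green}. The inequality for Hill's equation that we average
is known in convex geometry~\cite{lutwak,acw}; we include its proof.

\section{Some facts from the geometry of geodesic circles}

\subsection{The flow and the Jacobi equation}

We begin by fixing notation. Throughout, $M$ is a closed connected
oriented surface with a smooth Riemannian metric. It has area $A$,
area form $dA$, Gaussian curvature $K$ and Euler characteristic
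$\chi$. The mean value of the curvature is $\Kb=2\pi\chi/A$.

The unit tangent bundle $SM$ carries the standard coframe
$\alpha,\beta,\psi$. At a unit vector $v$, the forms $\alpha$ and
$\beta$ are the components of a displacement along $v$ and along its
left normal, and $\psi$ is the connection form. We do not distinguish
forms on $M$ from their pull-backs to $SM$. Then
$\alpha\wedge\beta=dA$ and
\begin{equation}\label{eqstructure}
 d\alpha=\psi\wedge\beta,\qquad d\beta=-\psi\wedge\alpha,\qquad
 d\psi=-K\,\alpha\wedge\beta .
\end{equation}
The volume form $\mu=\alpha\wedge\beta\wedge\psi$ has total mass
$2\pi A$. Let $X$ and $V$ be the vector fields dual to $\alpha$ and
$\psi$.

A \textit{geodesic circle of curvature $\ka$} is a unit speed curve
with constant geodesic curvature $\ka$. Such curves are the
projections of the orbits of $X_\ka=X+\ka V$. We denote the flow of
$X_\ka$ by $\Phi^\ka_s$. Put
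\begin{equation}\label{eqomega}
 \psi_\ka=\psi-\ka\alpha,\qquad
 \omega=\beta\wedge\psi_\ka=\ka\,dA-d\alpha .
\end{equation}
The form $\omega$ is closed and equals $\iota_{X_\ka}\mu$. Hence the
flow preserves $\mu$.

The forms $\beta$ and $\psi_\ka$ annihilate $X_\ka$, and
\eqref{eqstructure} gives
$L_{X_\ka}\beta=\psi_\ka$ and $L_{X_\ka}\psi_\ka=-(K+\ka^2)\beta$.
So for $\xi\in T_vSM$ the function $J(s)=\beta(d\Phi^\ka_s\,\xi)$
satisfies the \textit{Jacobi equation}
\begin{equation}\label{eqjacobi}
 J''+qJ=0,\qquad q=K+\ka^2 ,
\end{equation}
with $J'=\psi_\ka(d\Phi^\ka_s\,\xi)$. This identifies
$T_vSM/\R X_\ka$ with the space of solutions, which we call Jacobi
fields. The form $\omega$ becomes the Wronskian.

We can also vary $\ka$ and keep $v$ fixed. Let
$\zeta(s)=\partial_\ka\Phi^\ka_s(v)$. Since $\partial_\ka X_\ka=V$,
$\beta(V)=0$ and $\psi_\ka(V)=1$, the function $z=\beta(\zeta)$
satisfies
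\begin{equation}\label{eqz}
 z'=\psi_\ka(\zeta),\qquad z''+qz=1,\qquad z(0)=z'(0)=0 .
\end{equation}

Choose Jacobi fields $J_1,J_2$ with Wronskian $1$. The plane curve
$y=(J_1,J_2)$ avoids the origin and turns counterclockwise about it.
If all Jacobi fields have period $\ell$, then $y$ makes a whole number
$m\geq1$ of turns in time $\ell$, and every non-zero Jacobi field has
$2m$ zeros per period. We call $m$ the \textit{rotation number}.

\subsection{Zoll values and the space of circles}

\begin{de}
A real number $\ka$ is a \textit{Zoll value} of $M$ if the orbits of
$X_\ka$ are the fibres of a smooth circle bundle $p\colon SM\to\G$.
In other words, all circles of curvature $\ka$ are closed, and their
length $\ell$ is a smooth function on $SM$.
\end{de}

Reversing the direction of the curves shows that $-\ka$ is a Zoll
value together with $\ka$. By the theorem of Gromoll and
Grove~\cite{gg}, if all geodesics of a metric on $S^2$ are closed,
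then they are simple and have the same length. So such a metric has
the Zoll value $0$.

Let $\ka$ be a Zoll value. The form $\omega$ descends to an area form
on the \textit{space of circles} $\G$, and we orient $\G$ by it. The
tangent space of $\G$ at a circle $\gamma$ is the space of Jacobi
fields along $\gamma$, all of which are periodic. Since
$\mu=\alpha\wedge\omega$, for every function $f$ on $SM$ we have
\begin{equation}\label{eqfubini}
 \int_{SM}f\,\mu=\int_{\G}\Bigl(\oint_\gamma f\,ds\Bigr)\,\omega .
\end{equation}

The length of a circle is $\ell=\oint\alpha$, and
$d\alpha(\xi,X_\ka)=-\ka\beta(\xi)$. Therefore
\begin{equation}\label{eqdl}
 d\ell(J)=-\ka\oint_\gamma J\,ds .
\end{equation}
If the circles are simple and bound discs on their left, then the area
$F$ of the disc satisfies
\begin{equation}\label{eqdf}
 dF(J)=-\oint_\gamma J\,ds .
\end{equation}
Thus $\ell-\ka F$ is constant. For $\ka\neq0$, circles of equal area
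are the same thing as circles of equal length, and the second
condition makes sense even if the circles are not simple.

The next statement is topological. Formula~\eqref{eqarea} is due to
Weinstein~\cite{weinstein} for $\ka=0$; compare~\cite{bk} for magnetic
flows.

\begin{prop}\label{proptop}
Let $\ka$ be a Zoll value. Then every circle has rotation number $1$,
the number $\Kb+\ka^2$ is positive, and
\begin{equation}\label{eqarea}
 a:=\int_\G\omega=A\sqrt{\Kb+\ka^2}.
\end{equation}
\end{prop}

\begin{proof}
Orient the fibres of $p$ by the flow, and let $e$ be the Euler number
of $p$. We normalize Euler numbers so that the unit tangent bundle of
a surface has Euler number equal to its Euler characteristic.

At each point of $SM$ the covector $\beta$ comes from a non-zero
covector on $\G$. This defines a bundle map $j\colon SM\to S^*\G$ to
the bundle of cotangent rays. Along an orbit it is given by the ray of
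$y(s)$. So $j$ is an orientation preserving covering of degree $m$ on
each fibre, where $m$ is the rotation number. Hence
\begin{equation}\label{eqme}
 \chi(\G)=me .
\end{equation}
Recall that a circle bundle with Euler number $e$ over an oriented
surface of genus $g$ has first homology group $\Z^{2g}\oplus\Z/e\Z$.
We apply this to the two fibrations of $SM$, over $M$ and over $\G$.

\textit{Suppose $\chi\neq0$.} Comparison of the homology groups gives
$\chi(\G)=\chi$ and $|e|=|\chi|$. By~\eqref{eqme}, $m=1$ and $e=\chi$.
Choose a $1$-form $\eta$ on $M$ with $d\eta=(1-K/\Kb)\,dA$, and put
\[
 \lambda=\alpha+\frac{\ka}{\Kb}\,\psi-\ka\eta .
\]
Then $d\lambda=-\omega$. So $T=\oint_\gamma\lambda$ does not depend on
$\gamma$, and $a=eT$. We have
$\lambda(X_\ka)=1+\ka^2/\Kb-\ka\eta(v)$, and the last term is odd in
$v$. Formula~\eqref{eqfubini} gives
$Ta=2\pi A\,(1+\ka^2/\Kb)$. Therefore
\[
 a^2=\chi\,Ta=A^2(\Kb+\ka^2).
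\]
As $a>0$, this proves the remaining claims.

\textit{Suppose $\chi=0$.} Now $H_1(SM)=\Z^3$, so $e=0$ and $\G$ is a
torus. For a closed $1$-form $\vartheta$ on $SM$, compute
$\int\vartheta\wedge\omega$ once by~\eqref{eqfubini} and once
by~\eqref{eqomega}. We obtain
\[
 a\,[\gamma]=\ka A\,[S_xM]\quad\text{in } H_1(SM;\R).
\]
Both classes are primitive integral classes. Hence $\ka\neq0$,
$a=|\ka|A$ and $[\gamma]=\pm[S_xM]$.

To find $m$ we use the theorem of Giroux and
Kanda~\cite{giroux,kanda}: the contact structures
\[
 \xi_n=\ker(\cos n\theta\,dx_1+\sin n\theta\,dx_2),\qquad n=1,2,\dots,
\]
on the $3$-torus are pairwise non-diffeomorphic. The distribution
$\ker\beta$ is the canonical contact structure of $S^*M\cong SM$. It
is also the pull-back by $j$ of the canonical contact structure of
$S^*\G$. So in flat coordinates $x_1,x_2$ on $\G$ it is
$\ker(\cos\phi\,dx_1+\sin\phi\,dx_2)$. Here
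$\phi\colon SM\to\R/2\pi\Z$ is monotone of degree $m$ on each orbit.

Pass to the finite covering of $SM$ that corresponds to the subgroup
of $\pi_1(SM)=\Z^3$ generated by $[\gamma]$ and $m\Z^3$. It is the
unit tangent bundle of a finite covering of $M$, so its contact
structure is diffeomorphic to $\xi_1$. It is also a circle bundle over
a finite covering of $\G$. On it $\phi=m\theta$, where $\theta$ is a
well-defined angle of degree one on the fibres. So the same contact
structure is diffeomorphic to $\xi_m$, and $m=1$.
\end{proof}

By~\eqref{eqfubini} with $f=1$, the mean value of $\ell$ over $\G$ is
\begin{equation}\label{eqmean}
 \frac1a\int_\G\ell\,\omega=\frac{2\pi}{\sqrt{\Kb+\ka^2}} .
\end{equation}

\subsection{The case of constant curvature}

If $K$ is constant, the Zoll values are the numbers $\ka$ with
$K+\ka^2>0$. A circle of curvature $\ka$ on the universal covering has
length and area
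\begin{equation}\label{eqmodel}
 \ell=\frac{2\pi}{\sqrt{K+\ka^2}},\qquad F=\frac{2\pi-\ka\ell}{K},
\end{equation}
where for $K=0$ and $\ka>0$ the second formula is read as
$F=\pi/\ka^2$. The Jacobi fields are sines and cosines, so $y(s)$ runs
along an ellipse centred at the origin. In particular,
$\ell\oint q\,ds=4\pi^2$.

\section{Closed circles: main results}

\subsection{Balanced circles and Hill's equation}

Formulae~\eqref{eqdl} and~\eqref{eqdf} single out the following
condition.

\begin{de}
An orbit of $X_\ka$ with period $\ell$, not necessarily minimal, is
\textit{balanced} if $\int_0^\ell J\,ds=0$ for every Jacobi field $J$
along it.
\end{de}

Consider an equation $J''+qJ=0$ with smooth $q$, all of whose
solutions have period $\ell$, and suppose that its rotation number is
$1$. Write
\[
 y=\frac{\be(\theta)}{u(\theta)},\qquad
 \be(\theta)=(\cos\theta,\sin\theta).
\]
Here $u$ is a positive smooth function on $\R/2\pi\Z$. Since the
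Wronskian is $1$, we have $ds=u^{-2}d\theta$. The radius $r=1/u$
satisfies $r''+qr=r^{-3}$, and $dr/ds=-u_\theta$. Hence
$q=u^3(u+u_{\theta\theta})$. We arrive at the formulae
\begin{equation}\label{eqhill}
 \ell=\int_0^{2\pi}u^{-2}d\theta,\qquad
 \int_0^\ell y\,ds=\int_0^{2\pi}u^{-3}\be\,d\theta,\qquad
 \int_0^\ell q\,ds=Q(u),
\end{equation}
where $Q(u)=\int_0^{2\pi}(u^2-u_\theta^2)\,d\theta$.

We shall use the Blaschke--Santal\'o inequality in the plane
\cite[Section~10.5]{schneider}. It states that every convex body $C$
has an interior point $w$ such that $|C|\,|(C-w)^\circ|\leq\pi^2$, and
that for this point equality holds only if $C$ is an ellipse with
centre $w$. Here $|\cdot|$ is the area and $\circ$ denotes the polar
body.

\begin{lm}\label{lmhill}
Let all solutions of $J''+qJ=0$ have period $\ell$ and mean value
zero, and let the rotation number be $1$. Then
\begin{equation}\label{eqsantalo}
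 \ell\int_0^\ell q\,ds\leq4\pi^2 .
\end{equation}
Equality holds only if $q\equiv(2\pi/\ell)^2$.
\end{lm}

\begin{proof}
Let $D$ be the compact star-shaped region bounded by $y$, let
$C=D^\circ$, and let $h$ be the support function of $C$. Then $1/h$ is
the radial function of the convex hull of $D$. So $0<h\leq u$, and
$Q(h)=2|C|$.

We first show that $Q(u)\leq Q(h)$. Put $v=u-h$. If $v(\theta)>0$, the
point $\be(\theta)/h(\theta)$ does not belong to $D$. It is therefore
not an extreme point of the convex hull, and lies inside a segment of
its boundary. Hence $h_{\theta\theta}+h=0$ near $\theta$. As $h$ is
positive, each component $I$ of the set $\{v>0\}$ is an arc of length
less than $\pi$. The Lipschitz function $v$ vanishes at the ends of
$I$. Integration by parts and Wirtinger's inequality give
\[
 \int_I(hv-h_\theta v_\theta)\,d\theta=0,\qquad
 \int_I(v^2-v_\theta^2)\,d\theta\leq0 .
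\]
Summing over $I$ we get $Q(u)\leq Q(h)=2|C|$.

Now let $w$ be the point given by the Blaschke--Santal\'o inequality
for $C$. We have $0<h-w\cdot\be\leq u-w\cdot\be$, and the function
$t^{-2}$ is strictly convex. Therefore
\begin{align*}
 2\,|(C-w)^\circ|&=\int(h-w\cdot\be)^{-2}d\theta
   \geq\int(u-w\cdot\be)^{-2}d\theta\\
  &\geq\int u^{-2}d\theta+2\int u^{-3}\,w\cdot\be\,d\theta=\ell .
\end{align*}
The last equality follows from~\eqref{eqhill} and the assumption that
the solutions have mean value zero. Thus
\[
 \ell\,Q(u)\leq2\ell\,|C|\leq4\,|C|\,|(C-w)^\circ|\leq4\pi^2 .
\]
If equality holds, then $h=u$, $w=0$, and $C$ is an ellipse centred at
the origin. So is $D$. After a unimodular change of $J_1,J_2$ the
function $u$ is constant, and $q=u^4=(2\pi/\ell)^2$.
\end{proof}

\begin{rem}
No sign of $q$ is required. For $q>0$ the region $D$ is convex, and
the first step of the proof is not needed.
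\end{rem}

\subsection{Circles of equal area}

Comparing Lemma~\ref{lmhill} with formula~\eqref{eqmean}, we see that
the inequality leaves no room once all circles are balanced. We state
this for a periodic flow whose period need not be minimal, since such
flows will appear as limits.

\begin{prop}\label{proprigid}
Suppose that $\Phi^\ka_\ell=\id$ for a number $\ell>0$ with
$\ell^2(\Kb+\ka^2)=4\pi^2$. Suppose that, for the period $\ell$, every
orbit is balanced and has rotation number $1$. Then $K$ is constant.
\end{prop}

\begin{proof}
Consider the continuous function
\[
 P(v)=\ell\int_0^\ell q(\Phi^\ka_sv)\,ds
\]
on $SM$. By Lemma~\ref{lmhill}, $P\leq4\pi^2$. The flow preserves
$\mu$, so the mean value of $P$ is $\ell^2(\Kb+\ka^2)=4\pi^2$. Hence
$P\equiv4\pi^2$. By the equality case of the lemma,
$K+\ka^2=(2\pi/\ell)^2$ along every orbit.
\end{proof}

\begin{thm}\label{thmarea}
\textnormal{(a)} Let all geodesics of a smooth metric on $S^2$ be
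closed, and let each of them divide the sphere into two discs of equal
area. Then the metric is round.

\textnormal{(b)} Let $\ka\neq0$ be a Zoll value of a closed oriented
surface, and let all circles of curvature $\ka$ have the same length.
Then the Gaussian curvature is constant.
\end{thm}

\begin{proof}
In case (a), $0$ is a Zoll value by~\cite{gg}, and $F$ is constant. So
all circles are balanced by~\eqref{eqdf}. In case (b) they are
balanced by~\eqref{eqdl}. In both cases $\ell$ is constant, and
\eqref{eqmean} gives $\ell^2(\Kb+\ka^2)=4\pi^2$. The rotation number
is $1$ by Proposition~\ref{proptop}. Now apply
Proposition~\ref{proprigid}.
\end{proof}

When the curvature is not constant, the lemma still applies to the
extremal circles.

\begin{cor}
Let $\ka\neq0$ be a Zoll value of a surface of non-constant curvature.
Then the mean value of $K$ along a longest circle of curvature $\ka$
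is strictly less than $\Kb$.
\end{cor}

\begin{proof}
A longest circle is balanced by~\eqref{eqdl}. By
Theorem~\ref{thmarea} its length $\ell$ exceeds the mean
length~\eqref{eqmean}. So the mean value of $K+\ka^2$ along it is at
most $4\pi^2/\ell^2<\Kb+\ka^2$.
\end{proof}

\subsection{Accumulation of Zoll values}

We now remove the condition on the areas and assume instead that there
are many Zoll values. The link between the two hypotheses is the
following observation.

\begin{lm}\label{lmbalanced}
Let $\ka_j\to\ka$ with $\ka_j\neq\ka$, and let $\ell_j\to\ell$ with
$0<\ell<\infty$. Suppose that $\Phi^{\ka_j}_{\ell_j}(v)=v$ for all $j$.
Then the orbit of $X_\ka$ through $v$ has period $\ell$ and is
balanced.
\end{lm}

\begin{proof}
By continuity $\Phi^\ka_\ell(v)=v$. In a chart at $v$, Taylor's
formula gives
\[
 (\ell_j-\ell)X_\ka+(\ka_j-\ka)\,\zeta(\ell)
 =O\bigl((\ell_j-\ell)^2+(\ka_j-\ka)^2\bigr).
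\]
Since $X_\ka\neq0$, it follows that $\ell_j-\ell=O(|\ka_j-\ka|)$.
Dividing by $\ka_j-\ka$ and passing to the limit, we see that
$\zeta(\ell)$ is a multiple of $X_\ka$. So the function $z$
of~\eqref{eqz} satisfies $z(\ell)=z'(\ell)=0$. For any Jacobi field
$J$,
\[
 \int_0^\ell J\,ds=\int_0^\ell J\,(z''+qz)\,ds
 =\bigl[Jz'-J'z\bigr]_0^\ell=0 . \qedhere
\]
\end{proof}

\begin{prop}\label{propfinite}
If the set of Zoll values has a finite accumulation point, then $K$ is
constant.
\end{prop}

\begin{proof}
Let $\ka_j\to\ka$ be Zoll values different from $\ka$. Denote by
$\ell_j$ the corresponding length functions on $SM$, and by $a_j$ the
areas~\eqref{eqarea}.

By~\eqref{eqdl} and Gronwall's inequality,
$|d\ell_j|\leq c\,\ell_j\,e^{c\ell_j}$ with $c$ independent of $j$.
So for every $L$ the functions $\min(\ell_j,L)$ are uniformly
Lipschitz. By Sturm's comparison theorem the $\ell_j$ have a common
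positive lower bound. After passing to a subsequence, they converge
uniformly, as maps to the compact interval $[0,\infty]$, to a
continuous function $\ell\colon SM\to(0,\infty]$.

Let $W$ be the open set where $\ell$ is finite. By
Lemma~\ref{lmbalanced}, for $v\in W$ the orbit of $X_\ka$ through $v$
has period $\ell(v)$ and is balanced. Passing to the limit
in~\eqref{eqdl}, we see that $d\ell_j\to0$ locally uniformly on $W$.
Hence $\ell$ is constant on each component of $W$. By continuity such
a component is also closed in $SM$. So $\ell$ is either a finite
constant or identically infinite.

\textit{Suppose that $\ell$ is a finite constant.} Then
$\Phi^\ka_\ell=\id$ and all orbits are balanced. For $\ka_j$ the curve
$y$ turns through the angle $2\pi$ in time $\ell_j$. So for $\ka$ it
turns through $2\pi$ in time $\ell$, and the rotation number is $1$.
Formula~\eqref{eqmean} gives in the limit $\ell^2(\Kb+\ka^2)=4\pi^2$.
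By Proposition~\ref{proprigid}, $K$ is constant.

\textit{Suppose that $\ell\equiv\infty$.} Here we adapt the argument
of Hopf~\cite{hopf}; see~\cite{bialy} for its magnetic version.
By~\eqref{eqfubini}, $a_j=\int_{SM}\ell_j^{-1}\mu\to0$. Then
\eqref{eqarea} shows that the function $q=K+\ka^2$ has mean value
zero.

Fix a smooth function $f$ on $SM$, and put $q_j=K+\ka_j^2$. Take a
circle $\gamma$ of curvature $\ka_j$ and a non-zero Jacobi field along
it. This field has exactly two zeros. On each of the two arcs between
them it is a first Dirichlet eigenfunction of $-\partial_s^2-q_j$,
with eigenvalue $0$. Hence $\oint(\varphi'^2-q_j\varphi^2)\,ds\geq0$
for every Lipschitz function $\varphi$ on $\gamma$ vanishing at the
two zeros.

Take $\varphi=f\cdot\min(1,d)$, where $d$ is the distance along
$\gamma$ to the nearer zero. It differs from $f$ only on a set of
length at most $4$. Therefore
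\[
 \oint_\gamma\bigl((X_{\ka_j}f)^2-q_jf^2\bigr)\,ds\geq-c_f ,
\]
where $c_f$ does not depend on $j$ or $\gamma$. Integrate over the
space of circles and let $j\to\infty$. Since $a_j\to0$, we obtain
\[
 \int_{SM}\bigl((X_\ka f)^2-qf^2\bigr)\,\mu\geq0 .
\]
For $f=1+tq$ the left-hand side is $-2t\int q^2\mu+O(t^2)$. Hence
$q\equiv0$, and $K\equiv-\ka^2$.
\end{proof}

It remains to consider small circles. This is the classical
case~\cite{baule,ab}; in our setting it has a short proof.

\begin{prop}\label{propsmall}
If the set of Zoll values is unbounded, then $K$ is constant.
\end{prop}

\begin{proof}
Let $\ka=1/\e$ be a large positive Zoll value. The rotation number is
$1$, so by Sturm's theorem every circle has length
$\e\,(2\pi+O(\e^2))$.

Take $x\in M$ and put $k=\e^2K(x)$. Multiply all lengths by $1/\e$ and
use normal coordinates at $x$. On the ball of radius $4$, the rescaled
metric differs by $O(\e^3)$ in $C^2$ from the metric of constant
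curvature $k$, uniformly in $x$. A circle through $x$ becomes a curve
of geodesic curvature $1$. For times in $[0,7]$ it is $O(\e^3)$-close
in $C^1$ to the circle of the model metric with the same initial
vector. It closes at a time $2\pi+O(\e^2)$, so this time differs by
$O(\e^3)$ from the period of the model circle.

Thus our circle is simple and bounds a small disc on its left. Its
rescaled length and area differ by $O(\e^3)$ from those of the model.
By~\eqref{eqmodel},
\[
 \ell/\e=2\pi-\pi k+O(\e^3),\qquad
 F/\e^2=\pi-\tfrac34\,\pi k+O(\e^3).
\]
It follows that
\[
 (\ell-\ka F)/\e=\pi-\tfrac{\pi}{4}\,\e^2K(x)+O(\e^3).
\]
The left-hand side is the same for all circles, by~\eqref{eqdl}
and~\eqref{eqdf}. Hence $\max K-\min K=O(\e)$, and $\e$ can be taken
arbitrarily small.
\end{proof}

An infinite set of real numbers is unbounded or has a finite
accumulation point. So Propositions~\ref{propfinite}
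and~\ref{propsmall} together give our main statement.

\begin{thm}\label{thmfinite}
A closed connected oriented surface with a smooth metric of
non-constant Gaussian curvature has only finitely many Zoll values.
\end{thm}

\section{Comparison with Zoll metrics and magnetic flows}

\subsection{Zoll metrics}

Theorem~\ref{thmfinite} cannot assert that there are no Zoll values,
because metrics on $S^2$ with all geodesics closed depend on a
functional parameter~\cite{besse,guillemin}. For each of them the
geodesics bisect the measure $K\,dA$, by the Gauss--Bonnet formula.
Theorem~\ref{thmarea}(a) says that they bisect $dA$ as well only when
the two measures are proportional.

\begin{ex}
The Zoll metrics of revolution are
\[
 \bigl(1+h(\cos r)\bigr)^2dr^2+\sin^2r\,d\phi^2 ,
\]
where $h$ is a smooth odd function on $[-1,1]$ with $|h|<1$ and
$h(1)=0$; see~\cite{besse}. Their area is $4\pi$. Every meridian
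bisects it, by symmetry. The cap $r\leq\pi/2$ has area
$2\pi\bigl(1+\int_0^1h\bigr)$, so the equator also bisects it if
$\int_0^1h=0$. Nevertheless, for $h\neq0$ some other geodesic does
not.
\end{ex}

\begin{ex}
Let all geodesics of a metric on the projective plane be simple closed
one-sided curves. Each of them lifts to a closed geodesic of the
covering sphere. The deck transformation is an isometry that preserves
this geodesic and interchanges its two sides. By
Theorem~\ref{thmarea}(a) the curvature is constant, which is Green's
theorem~\cite{green}. Of the antipodal symmetry, only the equality of
the two areas has been used.
\end{ex}

\subsection{Magnetic flows}

In physical terms $\ka$ is the ratio of the strength of a constant
magnetic field to the speed of the charge. Theorem~\ref{thmfinite}
then says that, unless the curvature is constant, the motion is Zoll
at only finitely many energies. The proof met three kinds of limits,
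which we collect in a table.

\begin{center}\small\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}\hline
 \textbf{Limit of Zoll values} & $|\ka|=\infty$
   & $0<\Kb+\ka^2<\infty$ & $\Kb+\ka^2=0$\\ \hline
 Length of circles & tends to $0$ & tends to a constant
   & tends to $\infty$\\ \hline
 Model curves & small circles & circles & lines, horocycles\\ \hline
 Source of rigidity & local expansion & Blaschke--Santal\'o
   & Hopf's inequality\\ \hline
\end{tabular}
\end{center}

It is essential that the field is constant. Asselle and
Benedetti~\cite{ab} found a non-constant field on a flat torus whose
flow is Zoll for arbitrarily weak rescalings. In our argument the
difference appears in equation~\eqref{eqz}. For a variable field $b$,
its right-hand side is $b$ in place of $1$, and one obtains
$\oint bJ\,ds=0$ in place of $\oint J\,ds=0$. The region $D$ then need
not have its centroid at the origin, and Lemma~\ref{lmhill} does not
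apply.

\end{document}
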